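# Stably ergodic and exponentially mixing strictly convex billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a nonempty open set of strictly convex planar tables, each bounded by two smooth arcs of positive curvature, whose billiard maps are Bernoulli and whose billiard flows mix exponentially. These tables violate the classical defocusing conditions and accumulate on the asymmetric lemons. Ergodicity comes from a perimeter bound for invariant sets, and the rate of mixing from an oscillatory estimate on a Young horseshoe.

## 1. Introduction

We prove that a strictly convex billiard can remain ergodic under all small smooth perturbations of its two boundary arcs, and that its flow can mix exponentially. This takes a section on which hyperbolicity is uniform and robust, control of orbits that slide along the boundary, and a Dolgopyat estimate that does not need a smooth stable foliation.

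By Lazutkin's theorem [La], a smooth table of positive curvature is never ergodic. The classical chaotic convex tables of Bunimovich [Bu] and Wojtkowski [Wo] have flat sides, which keep focusing collisions far apart. A strictly convex table with corners has arbitrarily short flights between focusing walls, so these constructions do not apply to it.

The candidates have been the *asymmetric lemons*, introduced by Chen, Mohr, Zhang and Zhang [CMZZ]. The lemon $\mathbb L(\phi_*,R)$ is the intersection of the unit disk with a disk of radius $R$ that cuts off an arc of angle $2\phi_*<\pi$. Hyperbolicity for large $R$ is due to Bunimovich, Zhang and Zhang [BZZ] and to Jin and Zhang [JZ]. Fan and Hasselblatt [FH1, FH2, FH3] proved ergodicity and the Bernoulli property for suitable $\phi_*<\tan^{-1}(1/3)$ and large $R$, and named mixing rates as a next step.

These works use that both arcs are circular. Grigo [Gr] showed that other strictly convex walls, with arbitrarily small curvature, can create stable periodic orbits. We know of no earlier open set of ergodic strictly convex tables, and of no rate of mixing for any strictly convex planar table. For billiard flows, exponential mixing was proved by Baladi, Demers and Liverani [BDL] for finite-horizon Sinai billiards. Superpolynomial rates are known for Bunimovich flowers [BM], and a polynomial bound for the stadium [BBM].

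In this paper a *table* is a convex domain $Q$ bounded by two $C^\infty$ arcs $\Gamma_1,\Gamma_2$ that meet at two corners $A,B$ and have positive curvature up to their endpoints. Tables carry the $C^\infty$ topology on pairs of arcs. We write $\rho(s)$ for the radius of curvature as a function of arclength. In the lemon, $\Gamma_1$ is the arc of the unit circle. The billiard flow $\Phi_t$ preserves the normalized volume $\mathbf m$ on $Q\times S^1$.

**Theorem A.** *For every $\phi_*\in(0,\pi/5)$ there is an $R_0$ such that, for $R>R_0$, the lemon $\mathbb L(\phi_*,R)$ has a neighborhood $\mathcal N$ for which the set*
$$\mathcal U=\{Q\in\mathcal N:\ \rho''<0\text{ on }\Gamma_1\}$$
*has the following properties.*

1. *$\mathcal U$ is open, and its closure contains the lemon.*
2. *The billiard map of every $Q\in\mathcal U$ is hyperbolic and Bernoulli.*
3. *For $Q$ in an open and dense subset of $\mathcal U$, the flow mixes exponentially: for each $\gamma\in(0,1]$ there are $C,c>0$ such that*
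$$\Big|\int v\cdot v'\circ\Phi_t\,d\mathbf m-\int v\,d\mathbf m\int v'\,d\mathbf m\Big|\le Ce^{-ct}\|v\|_{C^\gamma}\|v'\|_{C^\gamma}$$
*for all $t\ge0$ and $v,v'\in C^\gamma(\overline Q\times S^1)$.*

Taking $\phi_*$ small gives such tables arbitrarily close to a disk in the Hausdorff metric. The neighborhood $\mathcal N$ is not explicit. The lemons themselves lie on the boundary of $\mathcal U$: they have a continuum of diametral periodic orbits, which the condition $\rho''<0$ removes.

*Proof of Theorem A.* Take $R_0$ and $\mathcal N$ from Proposition 3.1. The set $\mathcal U$ is open by definition. To approximate the lemon, give $\Gamma_1$ the radius of curvature $1-\varepsilon s^2$ and close it with an arc of radius $R$. Item 2 is Theorem 5.4. Proposition 6.2 provides an open and dense subset of $\mathcal U$ on which a one-step expansion estimate holds. For those tables, item 3 is Theorem 8.1. ∎

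### 1.1. Structure of this paper

Section 2 fixes notation and analyzes sliding orbits. Section 3 proves cone invariance. The idea of narrowing the cone by extra reflections before a nearly tangent collision comes from [BZZ, JZ]. Section 4 builds a uniformly hyperbolic return map, following the strategy of [FH1] with a different section.

Section 5 proves ergodicity. It starts from a linear tail bound, as in the Sinai–Chernov method (see [LW]), and concludes with an argument on sets of finite perimeter. Section 6 obtains a horseshoe from the theorems of Young, Chernov and Zhang.

Sections 7 and 8 prove exponential mixing. They follow Dolgopyat's scheme [Do] and use Liverani's method [Li] of extracting cancellation from the symplectic area of small quadrilaterals.

## 2. Preliminaries

**Notation 2.1** (Collisions and orbit segments).

- A collision is a pair $(s,\theta)$, where $s$ is counterclockwise arclength and $\theta\in(0,\pi)$ is the angle from the tangent to the outgoing ray. The collision space $\mathcal M$ consists of two open rectangles. The billiard map $\mathcal F$ preserves area in the coordinates $(s,p)$, $p=-\cos\theta$. We set $d=\rho\sin\theta$.
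- We call $\Gamma_2$ the *wall*. A *link* joins consecutive collisions, and a *chord* is a link with both ends on $\Gamma_1$. Orbits stop at corners. An endpoint at a corner counts as a collision with $\Gamma_1$. A *connection* is an orbit segment from a corner to a corner.
- A *generalized segment* of $Q$ is a limit of orbit segments in tables tending to $Q$, with a fixed number of links and with angles bounded away from $0$ and $\pi$. It may pass through a corner. Since our corners are obtuse, it then makes one reflection, or two reflections joined by a link of length zero. There are at most two ways to continue through a corner.
- After extending the arcs slightly, every generalized segment has a smooth local map. By compactness, a strict inequality that holds on all generalized segments with given bounds on links and angles holds uniformly in nearby tables.
- A tangent vector is *increasing* if $ds\,d\theta\ge0$ and *decreasing* if $ds\,d\theta\le0$. The same words apply to curves. Time reversal $\theta\mapsto\pi-\theta$ exchanges the two notions.
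- $C$ and $c$ denote positive constants, and $a\asymp b$ means $cb\le a\le Cb$.

### 2.1. Jacobi fields

A tangent vector determines a Jacobi field $(Z,Z')$ along the orbit. Up to sign, a flight of length $t$ and a reflection act by
$$(Z,Z')\mapsto(Z+tZ',Z'),\qquad (Z,Z')\mapsto(Z,Z'-2Z/d).\tag{2.1}$$
On the outgoing line, $Z$ vanishes at signed distance $d/(1+\rho\,d\theta/ds)$ from the collision [CM, Ch. 3]. So a vector is increasing exactly when its field vanishes on the outgoing line at a distance in $[0,d]$ after the collision. It is decreasing exactly when its field vanishes on the incoming line at a distance in $[0,d]$ before the collision.

Call an orbit segment *positive* if no nonzero field is increasing at its start and decreasing at its end. Equivalently, all four entries of its derivative are nonzero and have the same sign. Concatenations of positive segments are positive.

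**Lemma 2.2** (Wojtkowski [Wo]). *If $\rho''<0$ on $\Gamma_1$, then every chord is positive.*

*Proof.* Let $\tau$ be the length of the chord. Along the subarc between its ends, let $\psi$ be the angle between the tangent and the chord, and let $h=\int\sin\psi\,ds\le0$ be the signed distance from the chord. Two integrations by parts give
$$\tau=\int\rho\,d(\sin\psi)=d_0+d_1+\int\rho''h\,ds>d_0+d_1 .$$
So the two intervals of focal points are disjoint. ∎

### 2.2. Slides

Consider small $\theta$ on either arc; angles near $\pi$ are symmetric. In Lazutkin's coordinates [La]
$$x=\int\rho^{-2/3}ds\in[0,X],\qquad y=4\rho^{1/3}\sin(\theta/2),$$
we have $\mathcal F(x,y)=(x+y+y^3f_1,\ y+y^4f_2)$. The $C^2$ norms of $f_1,f_2$ are bounded locally uniformly in the table.

In the variables $(x,Y)=(x,ny)$ with $Y\le2X$, this map is $(x+Y/n,Y)$ up to an error $O(n^{-3})$ in $C^2$. The discrete Gronwall inequality therefore gives, along orbits that stay on the arc,
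$$\mathcal F^n(x,y)=\big(x+ny+n^{-2}e_1(x,ny),\ y+n^{-3}e_2(x,ny)\big),\qquad\|e_i\|_{C^2}\le C.\tag{2.2}$$

Hence a collision with a small angle belongs to a monotone run of about $X/y$ collisions, leading from near one corner to near the other. Conversely, a long monotone run on one arc has a short link, so it is of this kind. A *slide* is a maximal monotone run on one arc with more than $n_0$ links, where $n_0$ is a large constant.

As its length tends to infinity, a slide converges to the arc itself, entered along the tangent at the *entry corner* and left along the tangent at the *exit corner*. Just before and just after it, the orbit hits the other arc transversally near these corners.

**Lemma 2.3** (Derivative along a slide). *Consider segments that start at a collision $z$ and consist of a slide with $n$ links and boundedly many other collisions, whose angles are bounded away from $0$ and $\pi$. Let $G$ be the local map of such a segment and $(x_n,y_n)$ the last collision of the slide. Then, locally uniformly in the table,*
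$$dx_n=n^2\big(\omega+O(1/n)\big),\qquad DG=n^2\big(e\otimes\omega+O(1/n)\big),\qquad D^2G=O(n^4).$$
*Here $|\omega|,|e|\asymp1$. The kernel of $\omega$ is spanned by the field that vanishes at the entry corner, and $e$ is a field that vanishes at the exit corner. Every intermediate collision has derivative $O(n^2)$, and $z$ is within $O(1/n)$ of its limit as $n\to\infty$.*

*Proof.* Describe the line that arrives at the slide by its direction $\psi$ and its distance $H$ from the parallel tangent of the arc. These are smooth local coordinates for $z$.

The first collision $(x,y)$ of the slide is a smooth function of $(\psi,\sqrt H)$, and $y=\sqrt H\,u(\psi,\sqrt H)$ with $u>0$. Also $x=O(1/n)$ and $ny=X+O(1/n)$. Thus $x$ and $y$ have first derivatives $O(n)$ and second derivatives $O(n^3)$, and
$$dy=\frac{u}{2\sqrt H}\,dH+O(1).$$
By (2.2), $dx_n=n\,dy+O(n)$, $dy_n=O(n)$, and the second derivatives of $x_n,y_n$ are $O(n^4)$. This gives the first formula, with $\omega$ a multiple of $dH$.

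The rest of the segment depends smoothly on $(x_n,y_n)$ near $(X,0)$. Let $e$ be its derivative in $x_n$ there. Both $\ker dH$ and $e$ come from the family of tangent lines of the arc, whose Jacobi field vanishes at the point of tangency. ∎

## 3. Invariant cones

A *passage* goes from a collision $P$ on $\Gamma_1$ through $n\ge1$ wall collisions to a collision $P'$ on $\Gamma_1$. It is *steep* if $n=1$ and $\sin\theta\ge3/R$ at the wall, and *flat* otherwise.

In the lemon, a flat passage has $d\le3$ at the wall, so it lies within $O(1/R)$ of the line $AB$. Its angles at $P$ and $P'$ are close to $\phi_*$ or $\pi-\phi_*$. Since $10\phi_*<2\pi$, for large $R$ the four collisions before $P$ and the four after $P'$ lie on $\Gamma_1$, away from the corners. This persists in nearby tables.

A *padded passage* is a flat passage together with the two preceding and the two following chords. A *half passage* consists of two chords, then $n\ge1$ wall collisions, and then a link that ends at a corner.

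**Proposition 3.1** (Passages). *For large $R$, the lemon has a neighborhood $\mathcal N$ in which the following hold, also for generalized segments.*

1. *Steep passages are positive.*
2. *Padded passages are positive.*
3. *The field that vanishes at the end of a half passage is strictly decreasing at its start.*
4. *No nonzero field vanishes at both ends of a connection whose intermediate collisions all lie on the wall.*

*Proof.* We first work in the lemon. Let $O$ be the center of the unit circle and $\ell=2\sin\phi_*$. Let $X_1,\dots,X_n$ be the wall collisions, with common value $d$, and let $\mathbf v,\mathbf v'$ be the first and last velocities. Write $d_0,d_0'$ for the values at $P,P'$.

The first line has its closest point to $O$ at distance $d_0$ after $P$. The last line has its closest point to $O$ at distance $d_0'$ before $P'$. Put
$$a=\langle X_1-O,\mathbf v\rangle,\qquad a'=-\langle X_n-O,\mathbf v'\rangle .$$
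A field that is increasing at $P$ vanishes at a signed distance $\alpha\in[a,a+d_0]$ before $X_1$. A field that is decreasing at $P'$ vanishes at a signed distance $\beta\in[a',a'+d_0']$ after $X_n$.

If $n=1$, then (2.1) shows that one field can do both only if $\alpha+\beta=2\alpha\beta/d$. Since $\alpha\beta\le(\alpha+\beta)^2/4$, this is impossible when
$$0<\alpha+\beta<2d.\tag{3.1}$$
The tangent at $X_1$ has distance at least $\cos\phi_*$ from $O$. So for $n=1$ we have $a+a'\ge2\sin\theta\cos\phi_*>0$.

*Steep passages.* Let $\tau,\tau'$ be the lengths of the two links. Then
$$\frac{6\cos\phi_*}{R}\le\tau+\tau'-d_0-d_0'\le\alpha+\beta\le\tau+\tau'\le4<6\le2d .$$
The quantities $\tau,\tau',d_0,d_0',d$ depend continuously on the wall collision and the table, even when the angle at $P$ or $P'$ tends to zero. So (3.1) persists in nearby tables. This proves item 1.

*Padded passages.* Two chords of the unit circle send increasing vectors to slopes $d\theta/ds\in[0,1/4]$. The ranges therefore shrink to
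$$\alpha\in[a,a+d_0/5],\qquad\beta\in[a',a'+d_0'/5].$$
By symmetry, let the passage run from near $A$ to near $B$. Let $\xi_j$ be the arclength from $A$ to $X_j$ along the wall. As $R\to\infty$ we have, uniformly in $n$,
$$d_0,d_0'=\tfrac\ell2+o(1),\qquad a=\xi_1-\tfrac\ell2+o(1),\qquad a'=\tfrac\ell2-\xi_n+o(1).$$
The first and last links meet the wall only once. Hence $\xi_1\le2d+o(1)$ and $\ell-\xi_n\le2d+o(1)$.

If $n=1$, adding these gives $2d\ge\ell/2-o(1)$. On the other hand, $0<\alpha+\beta\le\ell/5+o(1)$. So (3.1) holds.

If $n\ge2$, then also $\xi_1+2d\le\ell+o(1)$. Thus $\xi_1\le\ell/2+o(1)$ and $\xi_1-d/2\le\frac34\xi_1+o(1)$, which gives
$$\alpha-\frac d2\le\Big(\frac38-\frac12+\frac1{10}\Big)\ell+o(1)<0.\tag{3.2}$$
Likewise $\beta<d/2$.

Now measure from the midpoints of the segments that the lines cut from the large circle. From one midpoint to the next, (2.1) gives $\pm(Z,Z'+2Z/d)$. Put $\tilde\alpha=\alpha-d$ and $\tilde\beta=\beta-d$, both less than $-d/2$. A field that vanishes at both prescribed points would satisfy
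$$0=\tilde\alpha+\tilde\beta+\frac{2n}d\tilde\alpha\tilde\beta=\frac{\tilde\alpha\tilde\beta}{d}\Big(2n+\frac d{\tilde\alpha}+\frac d{\tilde\beta}\Big).\tag{3.3}$$
The last bracket exceeds $2n-4\ge0$, a contradiction.

*Half passages.* The last link joins two points of the wall. So $\xi_1+2d\le\ell+o(1)$ again, and (3.2) holds. The final corner corresponds to $\tilde\beta=d$. The middle expression in (3.3) is then $(2n+1)\tilde\alpha+d<0$. So no increasing vector vanishes at the corner.

*Wall connections.* Along $k$ links of a circle of radius $R$, we have $\partial s_k/\partial\theta_0=2kR\neq0$.

Now fix $R$. It remains to extend items 2–4 to nearby tables. For large $n$, apply Lemma 2.3. In the limit, two chords join the start of the segment to the entry corner, and two chords join the exit corner to the end. So $\ker\omega$ is strictly decreasing and $e$ is strictly increasing, uniformly near the lemon. This gives items 2 and 3, and item 4 follows from (2.2). The finitely many remaining values of $n$ follow from the lemon case by compactness. ∎

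**Corollary 3.2** (Corners are not conjugate). *For $Q\in\mathcal U$, no nonzero field vanishes at both ends of a connection. In particular, there are only countably many connections.*

*Proof.* Apart from the case in item 4, a connection is a concatenation of chords, steep passages and padded passages. It may also begin with a reversed half passage and end with a half passage. The field that vanishes at the first corner becomes strictly increasing and stays so. Hence it cannot vanish at the last corner. So each connection is isolated among those with the same itinerary. ∎

## 4. Expansion estimates and singularity curves

From now on $Q\in\mathcal U$.

**Definition 4.1** (The section). A *string* is a maximal sequence of consecutive collisions with $\Gamma_1$. A collision with $\Gamma_1$ is *kept* unless it belongs to a slide, or is among the first two or last two collisions of a string with at least five members.

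Whether a collision is kept is decided by the $N_0=n_0+5$ collisions on either side. Let $M$ be the set of kept collisions whose orbit avoids the corners for $N_0$ links in both directions. Let $T$ be the first return map to $M$, and let $S\subset M$ be the set of points that reach a corner before returning. The orbit segment from $z$ to $Tz$ is the *block* of $z$.

The set $M$ is open and symmetric under time reversal, and its angles are bounded away from $0$ and $\pi$. Every string other than a slide contains a kept collision.

The strings next to a flat passage have angles near $\phi_*$, so they are not slides. A slide on $\Gamma_1$ is flanked by steep passages, and then by strings with angles near $2\phi_*$, which are not slides either. Thus every block is either a padded passage or a concatenation of chords and steep passages. It contains at most one slide and boundedly many other collisions.

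For $n>n_0$, let $M_n$ be the set of points whose block contains a slide with $n$ links. Let $M_1$ be the rest of $M\setminus S$.

**Proposition 4.2** (The return map). *The following hold, with constants that are uniform on a neighborhood of $Q$.*

1. *On $M_n$, the four entries of $DT$ have the same sign and modulus $\asymp n^2$, and $\|D^2T\|\le Cn^4$. The block has at most $Cn$ collisions, each with derivative at most $Cn^2$.*
2. *Suppose the orbit of $z\in M$ ends in a corner. Then the nearby points that reach this corner along the same itinerary form a strictly decreasing arc.*
3. *Finitely many monotone $C^1$ arcs cover $\partial M$. Countably many $C^1$ arcs with slopes in $[-C,-c]$ cover $S$, and at most $C$ of them cover $S\cap\overline{M_n}$. The set $M_n$ lies within $C/n$ of a fixed finite set.*

*Proof.* Blocks are positive by Lemma 2.2 and Proposition 3.1. A segment from a kept collision to a corner is a concatenation of positive pieces, possibly followed by a half passage. This proves item 2.

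Both statements hold for generalized segments too. Compactness therefore gives items 1 and 3 for all segments with a bounded number of links. This covers $\partial M$, whose points lie at a corner or reach one within $N_0$ links, forward or backward.

For long slides, use Lemma 2.3. In the limit, one or more chords join $z$ to the entry corner, and one or more chords join the exit corner to $Tz$. So $\ker\omega$ is strictly decreasing and $e$ is strictly increasing. This gives item 1.

A point of $S\cap\overline{M_n}$ reaches a corner before the slide, at its end, or boundedly many links later. The first case has been treated. The other cases are given by an equation $g(x_n,y_n)=0$, with $g$ from a finite list. Here $\partial g/\partial x\ne0$: for a later corner, this is the argument of Corollary 3.2, started at the exit corner. By (2.2), each such equation defines one arc. By Lemma 2.3, its tangent is $\ker\omega+O(1/n)$. ∎

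A *u-curve* is a connected piece of a forward image of an increasing segment, or of an unstable manifold. Here a *stable manifold* is a curve in $M$ on which all $T^k$, $k\ge0$, are defined and whose images are all decreasing. Unstable manifolds are defined by time reversal.

**Corollary 4.3** (Uniform hyperbolicity and distortion). *There is a $\lambda>1$ such that every increasing vector $\mathbf u$ satisfies*
$$|DT^k\mathbf u|\asymp\|DT^k\|\,|\mathbf u|\ge c\lambda^k|\mathbf u|.$$
*All u-curves have bounded curvature. On a u-curve $W$ where $T^k$ is defined, the logarithm of the stretching factor of $T^k$ varies by at most $C|T^kW|$. Along a stable manifold, $\|DT^k\|$ varies by a bounded factor, and $T^k$ contracts by a factor $\asymp\|DT^k\|^{-1}$.*

*Proof.* In the coordinates $(s,p)$, the matrix $DT$ has determinant $1$ and comparable entries of one sign. So it maps the increasing cone into a fixed narrower cone. It also multiplies the form $ds\,dp$ on that cone by at least $1+c$. This proves the first claim.

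Let $j$ be the one-step stretching factor along a curve of curvature $\varkappa$. Since $T$ preserves area, the image has curvature at most
$$\varkappa j^{-3}+\|D^2T\|j^{-2}\le\varkappa j^{-3}+C .$$
Iterating gives the curvature bound. The derivative of $\log j$ along the curve is at most $C\varkappa+\|D^2T\|/j\le Cj$. Summing over the iterates gives the distortion bound. Time reversal and $\|DT^{-k}\|=\|DT^k\|$ give the last claim. ∎

**Lemma 4.4** (Filling). *Let $D$ be a closed Jordan region with $\partial D\subset M$. Suppose that $T^k$ is defined on $\partial D$, except possibly on the interior of one increasing side. Then $D\subset M$, and $T^k$ is defined and smooth on $D$.*

*Proof.* The collisions whose next link ends at a given corner form a graph over the whole open arc. This curve leaves every compact subset of its rectangle. So it cannot meet a closed disk without meeting the boundary of that disk.

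By induction, $\mathcal F^j$ is defined on $D$ for $|j|\le N_0$, with constant itinerary. Hence $D\subset M$. Continue the induction forward. The first corner hit in $D$ would occur along arcs with both ends on the exceptional side. These arcs are strictly decreasing by Proposition 4.2(2), so this is impossible. ∎

## 5. Local and global ergodicity

**Lemma 5.1** (Long manifolds). *Outside a subset of $M$ of area $C\varepsilon$, every point has stable and unstable manifolds that extend a distance $\varepsilon$ to both sides.*

*Proof.* Let $z$ have an infinite future orbit, and define $n_k$ by $T^{k-1}z\in M_{n_k}$. Suppose that for all $k\ge1$,
$$\operatorname{dist}\big(T^kz,\partial(TM_{n_k})\big)\ge C_1\varepsilon\lambda^{-k}n_k^{-2}.\tag{5.1}$$
Pull back a decreasing segment through $T^Nz$. As long as its pullback to time $0$ has length at most $2\varepsilon$, its pullback to time $k$ has length at most $C\varepsilon\lambda^{-k}n_k^{-2}$. If $C_1$ is large, it therefore stays away from the boundaries in (5.1). So it can be extended until it reaches length $\varepsilon$ on each side of $z$. A limit as $N\to\infty$ is the desired stable manifold.

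By Proposition 4.2(3) and time reversal, at most $C$ monotone arcs cover each $\partial(TM_n)$. Since $T$ preserves area, (5.1) fails on a set of area at most
$$C\varepsilon\sum_{k}\sum_n\lambda^{-k}n^{-2}\le C\varepsilon .$$
Unstable manifolds are symmetric. ∎

Call $E\subset M$ *locally saturated* if, outside some null set, $1_E$ is constant on every stable manifold and on every unstable manifold.

**Lemma 5.2** (Finite perimeter). *Every locally saturated set has perimeter at most $C$, with $C$ independent of the set.*

*Proof.* Suppose that $z$ and $z+h$ both satisfy the conclusion of Lemma 5.1 with $\varepsilon=C|h|$. Then the stable manifold of $z$ meets the unstable manifold of $z+h$.

The stable and unstable laminations of a hyperbolic billiard are absolutely continuous [KS]. So for almost every such pair, the intersection point avoids the exceptional null set, and $1_E(z)=1_E(z+h)$. Hence
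$$\int_{\mathbb R^2}|1_E(z+h)-1_E(z)|\,dz\le C|h|$$
for almost every $h$, and by continuity for every $h$. ∎

We use the following facts from [EG, Ch. 5]. The essential boundary $\partial^*E$ of a set of finite perimeter is rectifiable, and its length $\mathcal H^1(\partial^*E)$ equals the perimeter. If $\partial^*E$ has zero length in a connected open set, then $1_E$ is almost everywhere constant there.

**Lemma 5.3** (No invariant boundary). *Let $K\subset M$ be rectifiable, and suppose that $\sup_{k\in\mathbb Z}\mathcal H^1(T^kK)<\infty$, where $T^k$ is applied wherever it is defined. Then $\mathcal H^1(K)=0$.*

*Proof.* Let $K^+$ be the part of $K$ where the approximate tangent is increasing. The points where some $T^k$ with $k>0$ is undefined lie on countably many strictly decreasing arcs. Two rectifiable sets have the same tangent almost everywhere on their intersection. So these arcs meet $K^+$ in a set of zero length.

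Since $T^k$ is injective, we get $\mathcal H^1(T^kK)\ge c\lambda^k\mathcal H^1(K^+)$ for all $k>0$. Thus $K^+$ has zero length. The same argument with $T^{-k}$ handles the decreasing part. ∎

**Theorem 5.4** (Ergodicity). *The map $\mathcal F$ is hyperbolic and Bernoulli, and $T$ is mixing.*

*Proof.* Hyperbolicity follows from Corollary 4.3 and Kac's formula.

We use the Hopf argument in the form given in [Co]. For an invertible probability-preserving map of a metric space, every weak limit of the iterates of an $L^2$ function is, outside a null set, constant on stable sets and on unstable sets. In particular this holds for invariant functions.

Let $E\subset\mathcal M$ be invariant under $\mathcal F^q$. For almost every $z\in M$, the slide lengths along its orbit grow subexponentially. So by Proposition 4.2(1), points on its stable manifold are asymptotic under $\mathcal F$, and likewise in the past. Hence the sets $M\cap\mathcal F^jE$ are locally saturated.

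Their essential boundaries in $M$, for $0\le j<q$, form a set $K$ of finite length with $T^kK\subset K$ for all $k$. By Lemma 5.3, each $1_{\mathcal F^jE}$ is locally constant on $M$.

Every point of $\mathcal M$ that is not on a connection has an iterate in $M$. By Corollary 3.2, these functions are therefore locally constant outside a countable set. The complement of a countable set in a rectangle is connected. So each $\mathcal F^jE$ is, up to a null set, a union of the two rectangles of $\mathcal M$. The image of the rectangle over $\Gamma_1$ meets both rectangles in positive measure, so $E$ is trivial.

Thus every power of $\mathcal F$ is ergodic. An ergodic hyperbolic billiard map has the K-property up to a finite cycle [KS], and it is Bernoulli if it has the K-property [CH]. So $\mathcal F$ is Bernoulli.

Finally, let $\mathcal B$ be the $T$-invariant $\sigma$-algebra of sets that are saturated, up to null sets, by the stable and unstable sets of $T$. For $E\in\mathcal B$, Lemma 5.2 applies to every $T^kE$. So by Lemma 5.3, $E$ is a union of components of $M$.

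Hence $\mathcal B$ is atomic, and the ergodic map $T$ permutes its atoms cyclically. The period-two orbit along the axis of the lemon is a steep passage, hence hyperbolic, so it persists in $\mathcal N$ (shrinking $\mathcal N$ if necessary). It gives a fixed point of $T$ in $M$, so there is only one atom. Weak limits of iterates are therefore constant, and $T$ is mixing. ∎

## 6. One-step expansion and the horseshoe

Two connections are *linked* if the first ends at the corner where the second starts, and their directions there are related by reflection in one of the two tangents, or in both successively. A table is *$N$-simple* if it has no linked pair with at most $N$ links in total.

**Lemma 6.1** (Simple tables). *The $N$-simple tables are open and dense in $\mathcal U$.*

*Proof.* On a connection with boundedly many links, the angles are bounded away from $0$ and $\pi$, because a small angle forces a long slide. So a limit of such connections is a chain of linked connections. This proves openness.

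For density, use induction on $N$, the case $N=1$ being trivial. Let $Q$ be $(N-1)$-simple. Then a limit of connections with fewer than $N$ links, in tables tending to $Q$, is a single connection of $Q$. By Corollary 3.2, these connections are finite in number, and each has exactly one continuation to nearby tables.

Now deform the arcs near the corners only, keeping the corners fixed and avoiding all intermediate collisions of these connections. The connections with fewer than $N$ links do not change. The four tangent directions at the corners, however, can be varied independently. For each pair of connections, being linked is a nontrivial affine condition on these directions. An arbitrarily small deformation therefore makes $Q$ $N$-simple. ∎

**Proposition 6.2** (One-step expansion). *For $Q$ in an open and dense subset of $\mathcal U$, there are a power $\hat T=T^m$ and a $\delta_0>0$ such that $\hat T$ expands increasing vectors by at least $2$, and*
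$$\sum_i\Lambda_i^{-1}\le\tfrac12\tag{6.1}$$
*for every increasing curve $W\subset M$ shorter than $\delta_0$. Here the $\Lambda_i$ are the minimal stretching factors of $\hat T$ on the components of $W$ where it is defined.*

*Proof.* Work in a neighborhood where the constants of Section 4 are uniform. Choose $m$ so that $T^m$ expands increasing vectors by at least $16$.

An increasing curve crosses a strictly decreasing arc at most once. So it meets each $M_n$ in at most $C$ components, and the one-step sum for $T$ is at most $C\sum n^{-2}$. Consequently, the components that pass through a slide with more than $n_1$ links contribute at most $mC^m/n_1$ to (6.1). Fix $n_1$ so that this is at most $1/4$.

Every other component ends at an endpoint of $W$ or at a point that reaches a corner within $N$ links, where $N$ depends only on $m$ and $n_1$. Suppose $Q$ is $N$-simple. We claim that a short $W$ contains at most three such points. Then there are at most four of these components, and (6.1) follows.

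If the claim fails, there are curves shrinking to a point $z$, each with four such points. Their orbits subconverge to generalized segments from $z$ that end at a corner. By simplicity, a generalized segment with at most $N$ links visits corners at most twice. Since there are at most two continuations at the first visit, there are at most three such segments from $z$. Each corresponds to one strictly decreasing arc near $z$, which an increasing curve meets at most once. This is a contradiction.

Lemma 6.1 completes the proof. ∎

For the rest of the paper, $Q$ is as in Proposition 6.2.

**Lemma 6.3** (Holonomy). *The stable holonomy $h$ between nearby unstable manifolds $W_1,W_2$ changes length by at most a bounded factor.*

*Proof.* For a component $V$ of $\hat T^kW_1$, let $J_V$ be the minimal stretching factor onto $V$. Put $\Sigma_k=\sum_VJ_V^{-1}$. Apply (6.1) to the short components. For the long ones, use the bounded one-step sum and $\sum_V|V|/J_V\le C$. This gives $\Sigma_{k+1}\le\Sigma_k/2+C$, so $\Sigma_k\le C$.

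Let $E\subset W_1$ be a compact subset of the domain of $h$, and put $E_V=E\cap\hat T^{-k}V$. By Lemma 4.4, $h(E_V)$ lies on a subarc of $W_2$ where $\hat T^k$ is defined. By Corollary 4.3, the stretching there is $\asymp J_V$, and corresponding points are within $C/J_V$ of each other at time $k$.

Pull back to time $0$, treating the two ends of $V$ separately. With $E_k$ the $C\lambda^{-k}$-neighborhood of $E$ in $W_1$, we obtain
$$|h(E_V)|\le C|E_k\cap\hat T^{-k}V|+CJ_V^{-2}.$$
Summing gives $|h(E)|\le C|E_k|+C\lambda^{-k}\Sigma_k$. Now let $k\to\infty$, and exchange $W_1$ and $W_2$ for the lower bound. ∎

**Theorem 6.4** (Chernov [Ch]; Chernov and Zhang [CZ, §§4–5]). *Let $T$ be a $C^2$ diffeomorphism, onto its image, of an open planar domain minus a closed null set $S$. Let $\hat T$ be a power of $T$. Assume the following.*

- *$\hat T$ has continuous, uniformly transverse, invariant stable and unstable cone fields, with expansion and contraction by a fixed factor. Its forward singularity curves are tangent to the stable cones, and its backward ones to the unstable cones.*
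- *$\hat T$ preserves a mixing SRB measure.*
- *Unstable manifolds have bounded curvature. Their distortion tends to zero uniformly with the distance between image points. Stable holonomies have Jacobians bounded above and below.*
- *Each unstable curve meets $S$ in a countable set with boundedly many accumulation points, and the $k$th point of a monotone sequence lies within $Ck^{-c}$ of its limit.*
- *The one-step expansion sum for $\hat T$ on short unstable manifolds is bounded by a constant less than $1$.*

*Then $\hat T$ has a horseshoe in the sense of Young [Yo], with an exponential tail of return times.*

The hypotheses hold by Propositions 4.2 and 6.2, Corollary 4.3, Theorem 5.4 and Lemma 6.3. As cones we take the slopes in $[c,C]$ and in $[-C,-c]$. The conclusion means the following [Yo, §§1–3].

**(H1)** There is a compact set $\Lambda$, the intersection of a family of stable leaves $\gamma^s$ with a family of unstable leaves. Each stable leaf meets each unstable leaf once. The set $\Lambda$ has positive length on the unstable leaves.

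**(H2)** Up to a null set, $\Lambda$ is a countable disjoint union of sets $\Lambda_a$, each saturated by stable leaves. The map $f=\hat T^{R_a}$ sends $\Lambda_a$ onto a subset of $\Lambda$ saturated by unstable leaves. It maps stable leaves into stable leaves, and its inverse maps unstable leaves into unstable leaves.

**(H3)** Fix an unstable leaf $W_*$, and identify $Y=\Lambda\cap W_*$, up to a null set, with the one-sided full shift on the letters $a$. The quotient of $f$ preserves a probability $\mu$ whose density with respect to length is bounded above and below, and $\mu(R>k)\le Ce^{-ck}$. Its transfer operator is
$$L^n\psi(y)=\sum_{|w|=n}g_w(y)\psi(wy),\qquad L1=1 .$$
There is a $\vartheta<1$ such that $g_w(y)/g_w(y')=1+O(\vartheta^k)$ whenever $y,y'$ agree in their first $k$ letters. The operator $L$ has a spectral gap on the corresponding Hölder space.

**(H4)** The natural extension $\hat\mu$ of $\mu$ projects to an $f$-invariant measure $\nu$ on $\Lambda$, and the tower over $\nu$ projects to normalized area. In particular, $\nu\le C\cdot\mathrm{area}$.

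For a word $w$, write $[w]$ for its cylinder and $f_w$ for the corresponding power of $\hat T$. Corollary 4.3 and Lemma 6.3 give
$$g_w\asymp\mu[w]\asymp\|Df_w\|^{-1}\le C\lambda^{-|w|},\qquad\mu[uw]\asymp\mu[u]\mu[w].\tag{6.2}$$

**Lemma 6.5** (A moment bound). *There is a $\delta>0$ such that $\sum_a\mu[a]^{1-\delta}<\infty$.*

*Proof.* Since $\sum n^{-3/2}<\infty$, Proposition 4.2 gives $\sum_VJ_V^{-3/4}\le C^k$, where $V$ runs over the components of $\hat T^kW_*$. By (6.2),
$$\sum_{R_a=k}\mu[a]^{3/4}\le C\sum_V|V|J_V^{-3/4}\le C^{k}.$$
Interpolate this with $\sum_{R_a=k}\mu[a]\le Ce^{-ck}$ by Hölder's inequality. ∎

## 7. Cancellation in the transfer operator

Rotate the coordinates $(s,p)$ by $45^\circ$ to coordinates $(\xi,\eta)$ in which horizontal segments are u-curves. Unstable leaves are then graphs over $\xi$, and stable leaves are graphs over the height $\eta$.

### 7.1. The roof function

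Let $\varphi\le CR$ be the flight time of the return $f$, and let $\varpi=\cos\theta\,ds$. The first variation of length gives
$$f^*\varpi-\varpi=d\varphi,\qquad d\varpi=ds\wedge dp .$$
For $z\in\Lambda$, let $\chi(z)$ be the integral of $\varpi$ along the path that starts at a base point of $W_*$, follows $W_*$ to $\gamma^s(z)$, and then follows $\gamma^s(z)$ to $z$. Put
$$r=\varphi+\chi-\chi\circ f .$$
The first identity above shows that $r$ is constant on stable leaves. So $r$ is a function on $Y$, with $|r|\le CR$.

Let $r_n$ be its Birkhoff sums, and put $r_w(y)=r_{|w|}(wy)$. Let $W_w$ be the unstable leaf that contains $f_w([w])$. By the same identity, $r_w(y')-r_w(y)$ is the integral of $\varpi$ around the quadrilateral bounded by
$$W_*,\quad W_w,\quad\gamma^s(y),\quad\gamma^s(y').$$
By Stokes' theorem, it is the oriented area of this quadrilateral.

**Lemma 7.1** (Linearization). *Fix a word $u$ and a point $y_0\in[u]$. For $y\in[u]$, put $t(y)=\xi(f_uy)-\xi(f_uy_0)$. Let $\eta_w$ be the height at which $W_w$ meets $\gamma^s(y_0)$. There is a monotone function $\kappa$ of the height, with $|\kappa'|\asymp\mu[u]$ and $|\kappa|\le C\mu[u]$, such that for all words $w$ and all $y\in[u]$,*
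$$r_w(y)-r_w(y_0)=\kappa(\eta_w)\,t(y)+O\big(\mu[u]\,(t(y)^2+\mu[u])\big).$$
*In particular, $|r_w(y)-r_w(y_0)|\le C\mu[u]$.*

*Proof.* By (H2), $f_u$ is defined on the boundary of the quadrilateral. By Lemma 4.4, it is smooth on the whole quadrilateral, including the gaps of $\Lambda$.

Consider a horizontal segment at height $\eta$ that joins the two stable sides within the quadrilateral. The images of these sides have length $O(\mu[u])$. So the image of the segment is a u-curve whose $\xi$-extent is $t(y)+O(\mu[u])$.

Let $k(\eta)$ be the reciprocal of $\partial_\xi(\xi\circ f_u)$ at the point of $\gamma^s(y_0)$ with height $\eta$. It has constant sign, and $|k|\asymp\mu[u]$. By the curvature and distortion bounds, the segment has signed length
$$k(\eta)\,t(y)+O\big(\mu[u]\,(t(y)^2+\mu[u])\big).$$
Now integrate over $\eta$, taking $\kappa'=\pm k$ with $\kappa=0$ on $W_*$. The unstable sides have length $O(\mu[u])$, so the heights near them contribute only $O(\mu[u]^2)$. ∎

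**Lemma 7.2** (Nonconcentration). *For every $y_0\in Y$ and every interval $I$,*
$$\sum_{|w|=n,\ \eta_w\in I}\mu[w]\le C(|I|+\lambda^{-n}).$$

*Proof.* Let $u$ be a prefix of $y_0$ with $\mu[u]\le\lambda^{-n}$. Consider the two-sided sequences with future $u$ and with a past $w$ such that $\eta_w\in I$. Their $\hat\mu$-measure is comparable to $\mu[u]$ times the sum in question.

Their images in $\Lambda$ lie within $C\mu[u]$ of a subarc of $\gamma^s(y_0)$ of length $C(|I|+\lambda^{-n})$. By (H4), their measure is therefore at most $C\mu[u](|I|+\lambda^{-n})$. ∎

### 7.2. The Dolgopyat estimate

We may take $\vartheta\in(\lambda^{-1},1)$ as close to $1$ as we like. Let $|\psi|_\vartheta$ be the least constant such that $|\psi(y)-\psi(y')|\le|\psi|_\vartheta\vartheta^k$ whenever $y,y'$ agree in their first $k$ letters. For $\zeta=\sigma+ib$, put
$$L_\zeta\psi=L(e^{-\zeta r}\psi),\qquad\|\psi\|_b=|\psi|_\infty+\frac{|\psi|_\vartheta}{1+|b|}.$$

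Let $\epsilon>0$. Choose $\bar r_a=CR_a\ge\sup|r_a|$, and extend $\bar r$ additively to words. By the exponential tail and dominated convergence, for all small enough $|\sigma|$,
$$\sum_{|w|=n}g_w(y)\,e^{4|\sigma|\bar r_w}\le e^{\epsilon n}\qquad\text{for all }n\text{ and }y.\tag{7.1}$$
Together with (H3) and the last claim of Lemma 7.1, this gives
$$\|L_\zeta^n\psi\|_b\le Ce^{\epsilon n}\big(|\psi|_\infty+\vartheta^n\|\psi\|_b\big).\tag{7.2}$$

**Proposition 7.3** (Resolvent bound). *There are $\sigma_0,b_0>0$ such that $(1-L_\zeta)^{-1}$ is meromorphic for $|\sigma|<\sigma_0$. For $|b|\ge b_0$ it is holomorphic there, with $\|(1-L_\zeta)^{-1}\|_b\le C|b|$.*

*Proof.* By symmetry, let $b$ be large and positive. Let $n=\lceil C_2\log b\rceil$. Choose $C_2$ so that $\vartheta^n\le b^{-2}$, and so that $L^n$ differs from integration by $O(b^{-2})$ in the Hölder norm. Let $\|\psi\|_b\le1$. We first prove that
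$$\int|L_\zeta^n\psi|\,d\mu\le Ce^{\epsilon n}b^{-c_1},\tag{7.3}$$
with $c_1\in(0,1)$ independent of $\epsilon$.

*Step 1: good cylinders.* Partition $Y$ by stopping each sequence at its first prefix $u$ with $\mu[u]\le b^{-2/3}$. Then $|u|\le C\log b$. Call $u$ *good* if
$$\mu[u]\ge b^{-3/4}\quad\text{and}\quad|u|\ge c_2\log b .$$

If the first condition fails, the last letter $a$ of $u$ has $\mu[a]\le Cb^{-1/12}$. By Lemma 6.5, this happens on a set of measure at most $Cb^{-\delta/12}\log b$. For $k=\lceil c_2\log b\rceil$, the second condition fails on a set of measure at most
$$b^{-2\delta/3}\sum_{|u'|=k}\mu[u']^{1-\delta}\le b^{-2\delta/3}C^k .$$
For small $c_2$, the cylinders that are not good therefore contribute at most $Ce^{\epsilon n}b^{-c}$ to (7.3).

*Step 2: freezing the amplitudes.* Let $u$ be good. Split $[u]$ according to intervals $I$ of length $l=b^{-1/5}$ for the value of $\xi\circ f_u$. The image of $\mu|_{[u]}$ under this function has density at most $C\mu[u]$. Choose a point $y_0$ in each nonempty piece, and put
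$$c_w=g_w(y_0)e^{-\zeta r_w(y_0)}\psi(wy_0).$$

On this piece, the weights $g_w$ vary by a factor $1+O(\vartheta^{|u|})$, and $\psi(wy)$ varies by $O(b\vartheta^n)$. The error in Lemma 7.1, multiplied by $b$, is at most
$$Cb\,\mu[u]\,(l^2+\mu[u])\le Cb^{-1/15}.$$
So by (7.1),
$$L_\zeta^n\psi(y)=\sum_{|w|=n}c_we^{-ib\kappa(\eta_w)t(y)}+O(e^{\epsilon n}b^{-c}).$$

*Step 3: orthogonality.* By the density bound, it suffices to estimate this sum on the whole interval of $t$ corresponding to $I$. Its mean square over that interval is at most
$$\sum_{w,w'}|c_w||c_{w'}|\min\Big\{1,\ \frac{2}{bl\,|\kappa(\eta_w)-\kappa(\eta_{w'})|}\Big\}.$$
Here $bl\,|\kappa(\eta_w)-\kappa(\eta_{w'})|\ge cb^{1/20}|\eta_w-\eta_{w'}|$.

The pairs with $|\eta_w-\eta_{w'}|\ge b^{-1/40}$ thus contribute at most $Ce^{2\epsilon n}b^{-1/40}$. By Lemma 7.2, the other pairs have total weight $\sum\mu[w]\mu[w']\le Cb^{-1/40}$. By Cauchy–Schwarz and (7.1), they contribute at most $Ce^{2\epsilon n}b^{-1/80}$. Summing over $I$ and $u$ proves (7.3).

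*Step 4: iteration.* Put $\psi_1=L_\zeta^n\psi$. By Cauchy–Schwarz, the spectral gap of $L$, (7.2) and (7.3),
$$|L_\zeta^n\psi_1|^2\le e^{\epsilon n}L^n(|\psi_1|^2)\le Ce^{3\epsilon n}b^{-c_1}.$$
One more application of (7.2) gives $\|L_\zeta^{3n}\|_b\le Ce^{3\epsilon n}b^{-c_1/2}$. Choose $\epsilon$ with $3\epsilon C_2<c_1/4$ and $e^\epsilon\vartheta<1$, and choose $\sigma_0$ accordingly. Then $\|L_\zeta^{3n}\|_b\le1/2$ for large $b$, and the resolvent bound follows from (7.2).

Finally, let $E_k$ be the averaging operator over cylinders of length $k$. Then $L_\zeta^kE_k$ is a norm-convergent sum of operators of rank one, so it is compact. As in (7.2), $L_\zeta^k(1-E_k)$ has norm at most $C(1+|b|)(e^\epsilon\vartheta)^k$. So $1-L_\zeta$ is a holomorphic family of Fredholm operators. Its inverse is meromorphic by the analytic Fredholm theorem. ∎

## 8. Decay of correlations

The reduction below is of a standard type; compare [Do, BBM].

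**Theorem 8.1** (Exponential mixing). *Every table in Proposition 6.2 satisfies Theorem A(3).*

*Proof.* Let $\|v\|_{C^\gamma},\|v'\|_{C^\gamma}\le1$ and $\int v\,d\mathbf m=0$. Put $\mathcal C(t)=\int v\cdot v'\circ\Phi_t\,d\mathbf m$ for $t\ge0$, and $\mathcal C(t)=0$ for $t<0$.

By (H4), the flow is a factor of the suspension of the two-sided shift $\mathsf S$ with roof $\varphi$. So for $\sigma>0$, the Laplace transform of $\mathcal C$ is
$$\widehat{\mathcal C}(\zeta)=\widehat{\mathcal C}_0(\zeta)+\frac1{\int\varphi\,d\nu}\sum_{n\ge1}\int e^{-\zeta r_n}\,V\cdot V'\circ\mathsf S^n\,d\hat\mu,\tag{8.1}$$
where
$$V=e^{\zeta\chi}\int_0^\varphi e^{\zeta t}v\circ\Phi_t\,dt,\qquad V'=e^{-\zeta\chi}\int_0^\varphi e^{-\zeta t}v'\circ\Phi_t\,dt .$$
The term $\widehat{\mathcal C}_0$ accounts for times before the first return. It is bounded and holomorphic for small $|\sigma|$.

*Regularity of $V$ and $V'$.* Consider sequences whose zeroth letter is $a$. By (6.2), $R_a\le C+C\log(1/\mu[a])$. So for small $|\sigma|$ we have $|V|\le C\mu[a]^{-\delta/8}$.

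Suppose two such sequences agree in all positions $|i|\le k$. Their points in $\Lambda$ are joined by a stable arc and an unstable arc, each of length $O(\lambda^{-k})$, on which $f_a$ is defined. The values of $\chi$ differ by $O(\lambda^{-k})$.

By Proposition 4.2(1) and (6.2), the number of collisions before the return, and the derivative of each, are at most $C\mu[a]^{-C}$. Comparing the two orbits link by link, the values of $V$ differ by at most $C(1+|b|)\mu[a]^{-C}\lambda^{-\gamma k}$.

Interpolate this with the supremum bound, and take $\vartheta$ close enough to $1$. The difference is then at most
$$C(1+|b|)\,\mu[a]^{-\delta/4}\,\vartheta^k.\tag{8.2}$$
The same holds for $V'$. The weight $\mu[a]^{-\delta/4}$ belongs to $L^4$ by Lemma 6.5.

*Continuation.* Let $\overline V$ be the conditional expectation of $V$ given the future. By (H3), it also satisfies (8.2). Hence $L_\zeta\overline V$ is Hölder, with $\|L_\zeta\overline V\|_b\le C(1+|b|)$.

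By freezing the letters in positions below $-k$ and telescoping, write $V'=\sum_{k\ge0}V'_k$. Here $V_k'$ depends only on positions $\ge-k$, and $\|V'_k\|_{L^4}\le C(1+|b|)\vartheta^k$.

The terms of (8.1) with $n\le k$ are bounded by $C(1+|b|)e^{\epsilon n}\vartheta^k$, so they have a holomorphic sum. The terms with $n>k$ sum to
$$\sum_{k\ge0}\int(1-L_\zeta)^{-1}L_\zeta\overline V\cdot e^{-\zeta r_k}\,V'_k\circ\mathsf S^k\,d\mu .$$
The factors $e^{-\zeta r_k}V_k'\circ\mathsf S^k$ have $L^1$ norms at most $C(1+|b|)(e^\epsilon\vartheta)^k$.

By Proposition 7.3, $\widehat{\mathcal C}$ therefore extends meromorphically to a strip around the imaginary axis. Its poles lie in a discrete set that does not depend on $v,v'$. For $|b|\ge b_0$ it is holomorphic and $O(|b|^3)$.

*No poles on the axis.* An eigenvalue $b$ of the flow would make $\widehat{\mathcal C}$ singular at $ib$ for some Hölder observables, since these are dense in $L^2$. So there is no eigenvalue with $|b|\ge b_0$. The flow is ergodic by Theorem 5.4, so its eigenvalues form a group. Hence $0$ is the only one.

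As $v$ has mean zero, its spectral measure has no atoms. Thus $\sigma\widehat{\mathcal C}(\sigma+ib)\to0$ as $\sigma\downarrow0$, for every $b$, and the imaginary axis carries no pole. So there is a $\sigma_1>0$, independent of $v,v'$, such that $\widehat{\mathcal C}$ is holomorphic for $\sigma\ge-\sigma_1$. On the line $\sigma=-\sigma_1$ it is at most $C(1+|b|)^3$.

*Inversion.* Let $\phi_h$ be a smooth probability density supported in $[0,h]$, obtained by rescaling a fixed one. Shifting the contour of the inverse Laplace transform to $\sigma=-\sigma_1$ gives
$$|\mathcal C*\phi_h(t)|\le Ch^{-5}e^{-\sigma_1t}.$$
The points that collide within time $h$ have measure $O(h)$. So $|\mathcal C(t)-\mathcal C*\phi_h(t)|\le Ch^\gamma$ for $t\ge h$. Taking $h=e^{-\sigma_1t/6}$ proves the theorem. ∎

**Remark 8.2** (Next steps). The following questions are not settled here.

1. The condition on linked connections is used only for (6.1). We expect exponential mixing on all of $\mathcal U$.
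2. The exponential rate concerns the flow. For the collision map, slides take many steps, and one expects a polynomial rate.
3. The lemons lie on the boundary of $\mathcal U$. Their diametral orbits should make the decay polynomial for the flow as well.
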